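# The Kac–Moody 2-category and the canonical basis beyond finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Webster proved that, in type ADE, the indecomposable 1-morphisms of the Kac–Moody 2-category give Lusztig's canonical basis of the modified quantum group. We prove this in every symmetric Kac–Moody type, together with the analogous statement for all tensor products of lowest and highest weight modules. We deduce that the structure constants of these bases are unimodal. By folding, we also realize the canonical basis of the modified quantum group in every symmetrizable type.

## 1. Introduction

Let $\Gamma$ be a finite quiver without loops, with vertex set $I$ and $h_{ij}$ arrows from $i$ to $j$. It defines a symmetric Kac–Moody algebra. Let $\mathbf f$ be the half quantum group and $\dot U$ the modified quantum group, with canonical bases $B$ and $\dot B$ [Lu].

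Let $\mathcal U$ be the idempotent-complete Khovanov–Lauda–Rouquier 2-category, in the form of [CL, W1]. We work over a field $k$ of characteristic $0$, with the geometric parameters
$$Q_{ij}(s,t)=(s-t)^{h_{ij}}(t-s)^{h_{ji}}\qquad(i\ne j).$$

Let $\underline\lambda=(\lambda^1,\dots,\lambda^\ell)$ be a sequence of dominant and antidominant weights. Webster [W1] constructed a category $\mathcal X^{\underline\lambda}$ that categorifies the tensor product $V_{\underline\lambda}$ of the corresponding simple integrable modules, with the lowest weight factors on the left. The canonical basis of $V_{\underline\lambda}$ is due to Lusztig [Lu] and Bao–Wang [BW].

### Previous results

* Varagnolo–Vasserot [VV] and Rouquier [Ro] showed that indecomposable projective modules over KLR algebras give $B$.
* Extending Lauda's result for $\mathfrak{sl}_2$ [La], Webster [W1, Theorem A] showed that the indecomposables of $\mathcal U$ give $\dot B$ **in type ADE**. He proved the analogue for $\mathcal X^{\underline\lambda}$ in symmetric type **when all weights are dominant**. He expected both restrictions to be unnecessary.
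* Fang–He [FH1, FH2, FH3] proved Lusztig's positivity conjecture for $\dot B$ in all symmetric types. They also identified the coefficients of a product $bb'$ with multiplication constants of a larger half quantum group, **provided one factor is spherical parabolic**. This means that it involves only the $E_i$, or only the $F_i$, of a finite type subdiagram.
* Lee [Le] showed that the indecomposables of $\mathcal U$ and $\mathcal X^{\underline\lambda}$ have the expected crystals, over any field.

Positivity and the crystal do not determine the basis. For $\widehat{\mathfrak{sl}}_2$ in characteristic $2$, the indecomposables give a positive basis with the right crystal that differs from $\dot B$ [W1, Example 7.9].

### New results

**Theorem A.** For every $\Gamma$, the classes of the self-dual indecomposable 1-morphisms of $\mathcal U$ are exactly the elements of $\dot B$. Moreover, $\mathcal U$ is mixed: for two such 1-morphisms,
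$$\dim_q\operatorname{Hom}(P,P')\in\delta_{P,P'}+q\mathbb N[[q]].$$

**Theorem B.** For every $\Gamma$ and every $\underline\lambda$, the category $\mathcal X^{\underline\lambda}$ is mixed, and its self-dual indecomposable objects give the canonical basis of $V_{\underline\lambda}$.

These are the two statements left open in [W1]. In type ADE the choice of parameters is immaterial [W1, Lemma 8.9], so they contain Webster's theorem. In general, neither the hypothesis on $k$ nor the one on $Q_{ij}$ can be dropped [W1, Example 7.9].

The next theorem removes the spherical hypothesis of Fang–He and strengthens positivity to unimodality.

**Theorem C.** Let $b,b'\in\dot B$ be arbitrary. There are a quiver with two more vertices than $\Gamma$, and canonical basis elements $c,c'$ of its half quantum group, such that every nonzero coefficient of $bb'$ is a coefficient of $cc'$.

Consequently, every structure constant of $\dot B$ is a sum of quantum integers $[n]=q^{n-1}+q^{n-3}+\dots+q^{1-n}$. The same holds for the matrix coefficients of $\dot B$ in the canonical basis of any $V_{\underline\lambda}$.

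In non-symmetric type, positivity fails, so Theorem A cannot hold literally. Let $\tau$ be an automorphism of $\Gamma$ such that no arrow joins two vertices of one orbit. The set $J$ of orbits carries a Cartan datum, and every symmetrizable Cartan datum arises in this way [Lu, 14.1].

**Theorem D.** Let $k=\mathbb C$. After adjoining roots of unity, the integral form of $\dot U(J)$ is isomorphic to the $\tau$-twisted Grothendieck ring of $\mathcal U$. The basis $\dot B(J)$ corresponds to the $\tau$-stable self-dual indecomposable 1-morphisms, with suitable equivariant structures.

### Method and credit

We approximate $\mathcal U$ by categories $\mathcal Q$. We then show that any finite set of objects of $\mathcal Q$ is covered by a *full* functor from the negative half of the 2-category of a larger quiver.

The idea of enlarging the quiver and exhausting a lowest weight module by Demazure modules is the "thickening" of Fang–He. We categorify this idea, but use none of their theorems. The approximation strategy and the finite type prototype of the covering are Webster's [W1, Lemma 1.16, Proposition 5.7]. Treating a framing as a vertex is Crawley-Boevey's trick, used for KLR algebras in [W4].

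## 2. Conventions and quoted results

Put $q=v^{-1}$, where $v$ is Lusztig's parameter. Weights are vectors $\zeta=(\zeta_i)\in\mathbb Z^I$. This loses nothing: for any root datum, the category $\mathcal U1_\zeta$ of 1-morphisms with source $\zeta$, and the basis $\dot B1_\zeta$, depend only on the integers $\zeta_i=\alpha_i^\vee(\zeta)$.

Our categories are graded, additive and idempotent-complete. Their graded Hom spaces are bounded below and finite-dimensional in each degree, so the Krull–Schmidt theorem holds. Functors and isomorphisms preserve degrees. The subcategory *generated* by some objects consists of the summands of finite sums of their shifts.

The composite $xy$ means "first $y$, then $x$". A *word* is a composite of the $E_i$ and $F_i$. We write $E_{\mathbf i}$ and $F_{\mathbf i}$ for words in one kind of generator. We use the following results.

**(F1)** [KL; W1, Theorems 3.4, 5.17; W3]. The Grothendieck ring of $\mathcal U$ is the integral form of $\dot U$. The 1-morphisms $E_i^{(n)}$ and $F_i^{(n)}$ are biadjoint up to shift. The commutation relations lift to isomorphisms. In particular, $E_iF_j\cong F_jE_i$ for $i\neq j$, and the words $F_{\mathbf i}E_{\mathbf j}$ generate $\mathcal U1_\zeta$. A contravariant duality lifts the bar involution, and each indecomposable has a unique self-dual shift.

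**(F2) Basis theorem** [KL, W3]. The algebra $\Pi=\operatorname{End}(1_\zeta)$ is a polynomial ring on bubbles of positive degree. For words $x,y$ with source $\zeta$, the $\Pi$-module $\operatorname{Hom}(x,y)$ is free. To get a basis, choose a reduced diagram for each matching of the endpoints compatible with labels and orientations. Then place any number of dots at a chosen point of each strand.

Write $\overline{\operatorname{Hom}}=\operatorname{Hom}/\Pi_+\operatorname{Hom}$. In terms of Lusztig's bilinear form,
$$\dim_q\overline{\operatorname{Hom}}(x,y)=(\overline{[x]},[y]).$$
Between words in the $E_i$ alone, or in the $F_i$ alone, $\overline{\operatorname{Hom}}$ is the corresponding piece $1_{\mathbf j}R1_{\mathbf i}$ of the KLR algebra $R$.

**(F3)** [KK, W2]. For dominant $\lambda$, there is a 2-representation $\mathcal L$ of $\mathcal U$ categorifying the simple module of lowest weight $-\lambda$. It is generated by objects $E_{\mathbf i}\xi_0$, and the KLR action gives
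$$\operatorname{Hom}(E_{\mathbf i}\xi_0,E_{\mathbf j}\xi_0)=1_{\mathbf j}R^\lambda1_{\mathbf i}.$$
Here $R^\lambda$ is the quotient of $R$ in which $\lambda_i$ dots on an $i$-strand next to $\xi_0$ give zero. In particular, $\operatorname{End}(\xi_0)=k$.

**(F4)** [VV, Ro]. The self-dual indecomposable projective $R$-modules correspond to $B$. Together with (F2), this says the following. The full subcategory $\mathcal U^-1_\zeta$ generated by the $F_{\mathbf i}1_\zeta$ has self-dual indecomposables $A_c$, for $c\in B$, with
$$[A_c]=c^-1_\zeta,\qquad \dim_q\operatorname{Hom}(A_c,A_{c'})\in\delta_{c,c'}+q\mathbb N[[q]].$$
Monomials in $\mathbf f$ have coefficients in $\mathbb N[q^{\pm1}]$ with respect to $B$.

**(F5)** [Lu, 25.2, 26.3.1; Ka]. In any symmetrizable type, $\dot B$ is almost orthonormal, meaning that $(b,b')\in\delta_{b,b'}+q\mathbb Z[[q]]$. A bar-invariant integral element of norm in $1+q\mathbb Z[[q]]$ lies in $\pm\dot B$. The elements of $\dot B1_\zeta$ are indexed by pairs $b,b'\in B$, and
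$$b\diamond_\zeta b'\in b^+b'^-1_\zeta+\sum\mathbb Z[q^{\pm1}]\,b_1^+b_1'^-1_\zeta .\tag{1}$$
The sum is over pairs whose weights satisfy $|b|-|b_1|=|b'|-|b_1'|\in\mathbb N[I]\setminus\{0\}$.

## 3. Two formal lemmas

Let $o(P,P')$ be the lowest degree occurring in $\operatorname{Hom}(P,P')$, or $+\infty$ if this space is zero. A category has **property (M)** if:

* $\operatorname{End}(P)_{\le0}=k$ for every indecomposable $P$;
* $o(P,P')+o(P',P)>0$ whenever the indecomposables $P,P'$ are not isomorphic up to shift.

This property does not refer to a duality. If there is a duality and $P,P'$ are self-dual, then $o(P,P')=o(P',P)$. So (M) is equivalent to mixedness whenever every indecomposable has a self-dual shift.

**Lemma 1.** Let $\Phi$ be a full functor.

1. $\Phi$ sends each indecomposable to an indecomposable or to zero.
2. If $P,P'$ are indecomposable and $\Phi P\cong\Phi P'\neq0$, then $P\cong P'$.
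3. The essential image of $\Phi$ is closed under summands. It has property (M) if the source does.

*Proof.* A quotient of the local algebra $\operatorname{End}(P)_0$ is local or zero, which gives (1). For (2), lift an isomorphism and its inverse. Neither composite of the lifts is nilpotent, so both are invertible. Part (3) follows from Krull–Schmidt and the fact that Hom spaces in the image are quotients of Hom spaces in the source. ∎

**Lemma 2.** Let $u,u'$ be 1-morphisms of $\mathcal U$. There is a finite list of triples $(\mathbf i,\mathbf j,d)$, depending only on $u,u'$, with the following property. For every $\mathcal U$-equivariant functor $\Phi$ and all objects $M,M'$ of the appropriate weights, the map
$$\operatorname{Hom}(uM,u'M')\to\operatorname{Hom}(u\Phi M,u'\Phi M')$$
is a retract of the direct sum of the maps
$$q^d\operatorname{Hom}(E_{\mathbf i}M,E_{\mathbf j}M')\to q^d\operatorname{Hom}(E_{\mathbf i}\Phi M,E_{\mathbf j}\Phi M').$$

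*Proof.* Let $u^\vee$ be right adjoint to $u$, so that $\operatorname{Hom}(uM,u'M')\cong\operatorname{Hom}(M,u^\vee u'M')$. By (F1), $u^\vee u'$ is a summand of a sum of shifts of words $F_{\mathbf k}E_{\mathbf j}$. Move $F_{\mathbf k}$ to the first argument by adjunction. Each step is given by 2-morphisms of $\mathcal U$, so it commutes with $\Phi$. ∎

Surjectivity and injectivity in a given degree pass to retracts. For example, Lemma 2 and (F3) show that the functor $\mathcal U1_{-\lambda}\to\mathcal L$, $x\mapsto x\xi_0$, is full. By Lemma 1 it is essentially surjective. We therefore identify
$$\mathcal L=\mathcal U1_{-\lambda}/\mathcal J,\qquad \xi_0=1_{-\lambda}.$$
The ideal $\mathcal J$ contains $\Pi_+$ and is stable under left composition with 1-morphisms.

## 4. Approximation and covering

Fix a weight $\zeta$, and write $\zeta=\mu-\lambda$ with $\lambda,\mu$ dominant. Form $\tilde\Gamma$ by adding a vertex $\infty$ and $\mu_i$ arrows $i\to\infty$ for each $i\in I$. Let $\tilde{\mathcal U}$ be its 2-category. Diagrams of $\mathcal U$ can be read in $\tilde{\mathcal U}$. Extend $-\lambda$ by zero at $\infty$.

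Put $Z=F_\infty$. This 1-morphism adds $\mu$ to the $I$-components of a weight, and
$$E_iZ\cong ZE_i\qquad(i\in I).\tag{2}$$
For a weight $\kappa$ of $\tilde\Gamma$, let $\mathcal C_\kappa\subset\tilde{\mathcal U}1_\kappa$ be the full subcategory generated by the words $uZx$, where $u,x$ have labels in $I$. It is a 2-representation of $\mathcal U$ under left composition.

A reduced diagram between two such words has a single $\infty$-strand. It runs from bottom to top and crosses only strands with other labels. So the dot $z$ on this strand commutes with all morphisms.

Let $\mathcal C^0$ be the quotient of $\mathcal C_{-\lambda}$ by $z$ and by all bubbles of positive degree at the source. By (F2), its Hom spaces have bases of reduced diagrams with dots on the $I$-strands only. Hence, for $x,y\in\mathcal U1_{-\lambda}$,
$$\overline{\operatorname{Hom}}(x,y)\xrightarrow{\ \sim\ }\operatorname{Hom}_{\mathcal C^0}(Zx,Zy),\qquad f\mapsto Zf.\tag{3}$$

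Define $\mathcal Q$ to be the quotient of $\mathcal C^0$ by the ideal generated by all $uZf$ with $f\in\mathcal J$. It is again a 2-representation of $\mathcal U$.

**Lemma 3.** The functor $\mathcal L\to\mathcal Q$, $x\mapsto Zx$, is fully faithful.

*Proof.* It is well defined by construction and full by (3). For faithfulness, consider a morphism
$$h=g_2\circ(uZf)\circ g_1:Zx\to Zy,$$
where $f:x'\to y'$ lies in $\mathcal J$ and $g_1,g_2$ are morphisms of $\mathcal C_{-\lambda}$. We must show that the image of $h$ in $\mathcal C^0$ lies in $Z\mathcal J$.

Let $\eta:1_{-\lambda}\to x'^\vee x'$ and $\varepsilon:x'x'^\vee\to1$ be the unit and counit. Put
$$w=x'^\vee y',\qquad \hat f=(x'^\vee f)\circ\eta:1_{-\lambda}\to w.$$
Then $\hat f\in\mathcal J$ and $f=(\varepsilon y')\circ(x'\hat f)$. By the interchange law,
$$h=\big[g_2\circ(uZ\varepsilon y')\circ(g_1w)\big]\circ(Zx\hat f).$$
The bracket is a morphism $Zxw\to Zy$. By (3), it equals $Zg$ in $\mathcal C^0$ for some $g$. Thus $h=Z(g\circ x\hat f)$ in $\mathcal C^0$, and $g\circ x\hat f\in\mathcal J$. ∎

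**Proposition 4 (approximation).** The equivariant functor $\Phi:\mathcal U1_\zeta\to\mathcal Q$, $u\mapsto uZ$, is full and kills $\Pi_+$. Fix $u,u'$ and an integer $D$. If all $\lambda_i$ are large enough, then
$$\overline{\operatorname{Hom}}(u,u')\to\operatorname{Hom}_{\mathcal Q}(uZ,u'Z)$$
is bijective in degrees at most $D$.

*Proof.* The basis diagrams between words $uZ$ and $u'Z$ can be drawn with the $\infty$-strand crossing nothing. So $\Phi$ is full. It kills $\Pi_+$ because $\operatorname{End}_{\mathcal Q}(Z)=k$ by Lemma 3.

Apply Lemma 2 to the induced functor on $\mathcal U1_\zeta/\Pi_+$. The list of triples does not depend on $\lambda$, so it suffices to treat $u=E_{\mathbf i}$ and $u'=E_{\mathbf j}$. The source of our map is then $1_{\mathbf j}R1_{\mathbf i}$. By (2), Lemma 3 and (F3), its target is isomorphic to $1_{\mathbf j}R^\lambda1_{\mathbf i}$ as a graded space.

For a fixed number of strands, $R$ is bounded below. So the kernel of $1_{\mathbf j}R1_{\mathbf i}\to1_{\mathbf j}R^\lambda1_{\mathbf i}$ lies in degrees at least $2\min_i\lambda_i-C$, with $C$ independent of $\lambda$. For large $\lambda$, our map is therefore a surjection between spaces of equal finite dimension in each degree at most $D$. ∎

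In finite type, the $F_i$ generate $\mathcal L$ from its highest weight object. In general there is no such object, and we use extremal objects instead.

Call a product of divided powers $\xi\in\mathcal L$ **good** if:

* $[\xi]$ is an extremal vector;
* $\operatorname{End}_{\mathcal L}(\xi)=k$;
* the functor $x\mapsto x\xi$, from 1-morphisms of $\mathcal U$ to $\mathcal L$, is full.

We have seen that $\xi_0$ is good.

**Lemma 5.** Any finite set of objects of $\mathcal L$ lies in the subcategory generated by the $F_{\mathbf i}\xi$, for some good $\xi$.

*Proof.* Let $\xi$ be good of weight $\kappa$, and let $i\in I$. We claim that there is a good $\xi'$ such that $U^-[\xi']$ contains $U^-[\xi]$ and is stable under $E_i$. Here spans are taken over $\mathbb Q(q)$. By the commutation relations, stability holds as soon as $E_i\xi'=0$.

If $\kappa_i\ge0$, then $E_i\xi=0$ by extremality, and we take $\xi'=\xi$.

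Suppose $\kappa_i=-n<0$. Put $E=E_i^{(n)}$, $F=F_i^{(n)}$ and $\xi'=E\xi$. Then $[\xi']$ is extremal, $E_i\xi'=0$, and $F\xi'\cong\xi$. By adjunction, $\operatorname{End}(\xi')$ is a shift of $\operatorname{Hom}(\xi,F\xi')$, so it is one-dimensional.

It remains to check fullness. The weight $\kappa'$ of $\xi'$ has $\kappa'_i=n$, so
$$EF1_{\kappa'}=\sum_{r=0}^n\begin{bmatrix}n\\ r\end{bmatrix}F_i^{(r)}E_i^{(r)}1_{\kappa'}$$
in $\dot U$. By (F1) and Krull–Schmidt, $1_{\kappa'}$ is a summand of $EF1_{\kappa'}$. Choose 2-morphisms $\iota:1\to EF$ and $p:EF\to1$ with $p\circ\iota=\mathrm{id}$.

Given $f:x\xi'\to y\xi'$, form
$$(y\iota\xi')\circ f\circ(xp\xi'):\ xE(F\xi')\to yE(F\xi').$$
Since $F\xi'\cong\xi$ and $\xi$ is good, this morphism is induced by a 2-morphism $g:xE\to yE$. Then $f$ is induced by $(yp)\circ(gF)\circ(x\iota)$. This proves the claim.

Start from $\xi_0$ and apply the claim successively to the letters of finitely many words $E_{\mathbf j}$. We obtain a good $\xi$ such that $U^-[\xi]$ contains all the corresponding vectors $[E_{\mathbf j}\xi_0]$. We can thus arrange that $U^-[\xi]$ contains the class of every indecomposable summand of the given objects.

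Classes of indecomposables, taken up to shift, are linearly independent. So each of these summands occurs, up to shift, in some $F_{\mathbf i}\xi$. ∎

**Proposition 6 (covering).** Let $\xi$ be good, with target $\kappa$ when read in $\tilde{\mathcal U}$. The equivariant functor
$$\Psi_\xi:\mathcal C_\kappa\to\mathcal Q,\qquad A\mapsto A\xi,$$
is full. Every object of $\mathcal Q$ is isomorphic to $\Psi_\xi(A)$ for some good $\xi$ and some $A\in\mathcal C_\kappa\cap\tilde{\mathcal U}^-1_\kappa$. Consequently, $\mathcal Q$ has property (M).

*Proof.* By Lemma 2 and (2), it suffices to check fullness on pairs of objects $Zx,Zy$. By Lemma 3, each morphism $Zx\xi\to Zy\xi$ in $\mathcal Q$ comes from a morphism $x\xi\to y\xi$ in $\mathcal L$. Since $\xi$ is good, the latter comes from a 2-morphism $x\to y$.

By (F1) and (2), $\mathcal Q$ is generated by the objects $F_{\mathbf i}ZM$ with $M\in\mathcal L$. A given object of $\mathcal Q$ requires only finitely many $M$. By Lemma 5, it lies in the subcategory generated by the $F_{\mathbf i}ZF_{\mathbf j}\xi$ for a single good $\xi$. Lemma 1(3) gives the second assertion.

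Finally, $\tilde{\mathcal U}^-1_\kappa$ has property (M), by (F4) for $\tilde\Gamma$. Apply the second assertion to the direct sum of two indecomposables of $\mathcal Q$, and use Lemma 1(3). ∎

## 5. Proof of Theorem A

Let $P,P'$ be self-dual indecomposables with source $\zeta$. By (F2),
$$\dim_q\operatorname{Hom}=\dim_q\Pi\cdot\dim_q\overline{\operatorname{Hom}},\qquad\dim_q\Pi\in1+q\mathbb N[[q]].$$
So $\operatorname{Hom}$ and $\overline{\operatorname{Hom}}$ have the same lowest term.

Choose $D\ge0$, with $D\ge o(P,P')$ if this number is finite. By Proposition 4, we can choose $\lambda$ so that $\Phi$ is bijective on $\overline{\operatorname{End}}(P\oplus P')$ in degrees at most $D$. Then $\Phi P$ and $\Phi P'$ are nonzero. By Lemma 1 they are indecomposable, and they are not isomorphic up to shift unless $P\cong P'$.

Property (M) for $\mathcal Q$ now gives $\operatorname{End}(P)_{\le0}=k$. For $P\not\cong P'$, it gives
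$$2\,o(P,P')=o(P,P')+o(P',P)>0.$$
Thus $\mathcal U$ is mixed.

By (F2) and (F5), $[P]=\pm\, b\diamond_\zeta b'$ for some $b,b'\in B$. Since the classes $[P]$ form a basis, each element of $\dot B$ arises from exactly one $P$.

To find the sign, choose monomials $\theta_{\mathbf i},\theta_{\mathbf j}\in\mathbf f$ in which $b,b'$ respectively occur. By (1), the coefficient of $b\diamond_\zeta b'$ in $E_{\mathbf i}F_{\mathbf j}1_\zeta$ is the product of these two coefficients. It is therefore a nonzero element of $\mathbb N[q^{\pm1}]$. The graded multiplicity of $P$ in $E_{\mathbf i}F_{\mathbf j}1_\zeta$ also lies in $\mathbb N[q^{\pm1}]$. Hence the sign is $+$. ∎

## 6. Proof of Theorem B

Webster's 2-category $\mathcal T$ [W1, Definition 4.3] adds *coloured* strands to the black strands of $\mathcal U$. Red strands point down and carry dominant weights. Blue strands point up and carry antidominant weights. Coloured strands do not cross one another.

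Let $\mathcal T^0$ be the category generated by the words with source $0$ and coloured strands $\underline\lambda$, modulo $\Pi_+$. Its Hom spaces are spanned by reduced diagrams, one for each matching, with dots on the black strands [W1, Proposition 4.5]. The category $\mathcal X^{\underline\lambda}$ is the quotient of $\mathcal T^0$ that kills every word with a black strand next to the source.

Form $\hat\Gamma$ by adding vertices $\infty_1,\dots,\infty_\ell$, with $|\lambda^r_i|$ arrows $i\to\infty_r$. Put $Z_r=F_{\infty_r}$ if the $r$-th strand is red, and $Z_r=E_{\infty_r}$ if it is blue. Let $\mathcal D\subset\hat{\mathcal U}1_0$ be the full subcategory generated by the words
$$u_\ell Z_\ell\cdots u_1Z_1u_0,$$
where the $u_r$ have labels in $I$. Let $\mathcal D^0$ be its quotient by the dots on the $Z_r$ and by the bubbles of positive degree at the source. As in Section 4, these elements are central.

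**Lemma 7.** There is a $\mathcal U$-equivariant equivalence $\mathcal T^0\simeq\mathcal D^0$.

*Proof.* Send black diagrams to themselves, and send the $r$-th coloured strand to $Z_r$. Send the two crossings of this strand with a parallel black $i$-strand to the KLR crossings. For upward strands, we use the half-turn rotations of the downward crossings, always rotated in the same direction. Send the two antiparallel crossings to the mates of the parallel ones, obtained by bending the black strand.

We check Webster's relations. Put $m=|\lambda^r_i|$.

* **Cups, caps and dots.** Black cups and caps slide across $Z_r$ by the definition of mates. Dots slide across $Z_r$ because $i\ne\infty_r$.
* **Parallel double crossings.** These equal $Q_{i\infty_r}(s,0)=s^m$, where $s$ is the black dot, as required.
* **Antiparallel double crossings.** By the mixed relations of $\hat{\mathcal U}$, both equal $c\cdot\mathrm{id}$ for a scalar $c$ independent of the weight. Consider an $i$-circle with $N$ dots that crosses $Z_r$ twice, choosing the weight and $N\geq 0$ so that its degree is zero. Pulling it off on one side gives a degree zero bubble with $N+m$ dots. Pulling it off on the other side gives $c$ times a degree zero bubble. Both bubbles equal $1$, so $c=1$.
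* **Triple crossings with both black strands parallel to $Z_r$.** This is the KLR braid relation with $\infty_r$ in the middle. For black labels $i,j$, its correction term is $\pm\delta_{ij}\sum_{a+b=m-1}s_1^as_2^b$. The sign is $+$ for red and, by rotation, $-$ for blue, as in $\mathcal T$.
* **Other triple crossings.** Start from the KLR braid relation with $\infty_r$ on the outside, which has no correction term. Bending one black strand gives the relations with one antiparallel strand. Bending both, and composing with the invertible antiparallel crossings, gives the relation with two. Any scalar produced by bending a black crossing is the same on both sides.

So the functor is well defined. It sends Webster's spanning set bijectively to a basis given by (F2), so it is an equivalence. ∎

We obtain a full, essentially surjective, equivariant functor
$$\mathcal D\to\mathcal X^{\underline\lambda}.\tag{4}$$
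By Theorem A for $\hat\Gamma$ and Lemma 1, $\mathcal X^{\underline\lambda}$ has property (M). It has a duality fixing all words, and every indecomposable has a self-dual shift [W1, Theorem 5.17]. Hence it is mixed.

We identify the basis by induction on $\ell$, the case $\ell=0$ being trivial. Let $V'$ and $\mathcal X'$ correspond to the first $\ell-1$ weights.

Suppose that $\lambda^\ell$ is dominant. Then $V_{\underline\lambda}=V'\otimes\Lambda$, where $\Lambda$ has highest weight vector $\eta$. By [W1, Proposition 6.7], $K_0(\mathcal X^{\underline\lambda})$ is the integral form of this module, and adding the last strand induces $x\mapsto x\otimes\eta$.

Recall from [BW] that the bar involution of $V'\otimes\Lambda$ is compatible with the action of $\dot U$ and sends $x\otimes\eta$ to $\bar x\otimes\eta$. The canonical basis element $b\diamond b'$ is bar-invariant. It equals $b\otimes b'$ plus a $q\mathbb Z[q]$-combination of pure tensors of basis vectors whose second factor has higher weight than $b'$.

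*The bar involutions agree.* This involution and the categorical duality are both antilinear. Both fix the classes of all words, and these classes span.

*The forms agree.* Adding the last strand is a fully faithful functor $\mathcal X'\to\mathcal X^{\underline\lambda}$. The proof is that of Lemma 3, with $f$ the identity of $E_i1_0$ or $F_i1_0$. So, by induction, the bilinear form defined by
$$(\overline{[X]},[Y])=\dim_q\operatorname{Hom}(X,Y)$$
agrees on $V'\otimes\eta$ with the product of the Shapovalov forms.

Both forms satisfy $(ux,y)=(x,\rho(u)y)$, where $\rho$ is the anti-involution of [Lu, 19.1.1]. For the first this is adjunction. For the second it follows from $\Delta\rho=(\rho\otimes\rho)\Delta$. The subspace $V'\otimes\eta$ is $U^+$-stable and generates the module. Writing $\rho(u)u'$ in the order $U^-U^0U^+$ therefore reduces any pairing $(u(x\otimes\eta),u'(y\otimes\eta))$ to pairings within this subspace. Hence the forms are equal.

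*The bases agree.* The canonical basis is almost orthonormal for the product form. The class of a self-dual indecomposable is integral and bar-invariant, with norm in $1+q\mathbb Z[[q]]$. So it equals $\pm\,b\diamond b'$ for some $b,b'$ [Lu, 14.2.2].

By induction, $b=[P']$ for some $P'\in\mathcal X'$. Choose $\mathbf j$ such that $b'$ occurs in $F_{\mathbf j}\eta$. Its coefficient is a nonzero element of $\mathbb N[q^{\pm1}]$. By triangularity, this is also the coefficient of $b\diamond b'$ in
$$F_{\mathbf j}(b\otimes\eta)=[F_{\mathbf j}Z_\ell P'].$$
As in Section 5, the sign is $+$.

If $\lambda^\ell$ is antidominant, the new factor stands on the left. The same argument applies with its lowest weight vector, and with $E$ and $F$ exchanged. ∎

## 7. Proof of Theorem C

By (F2), enlarging the quiver does not change $\overline{\operatorname{Hom}}$ between 1-morphisms with labels in $I$. So elements of $B$ and $\dot B$ remain canonical for a larger quiver. We may assume $bb'\neq0$.

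**Claim.** There are a quiver $\tilde\Gamma$ with one more vertex, an element $e\in B(\tilde\Gamma)$ and a weight $\kappa$ such that every nonzero coefficient of $bb'$ is a coefficient of $b\cdot e^-1_\kappa$ in $\dot U(\tilde\Gamma)$.

By Theorem A, write $b=[P]$ and $b'=[P']$. By Proposition 4, choose $\lambda$ so that $\Phi$ kills neither $P'$ nor any indecomposable summand of $PP'$. By Proposition 6 and Lemma 1, we have $\Phi(P')\cong q^d\Psi_\xi(A_e)$ for some $\xi$, $e$ and $d$. Both functors are equivariant for all of $\mathcal U$, so
$$\Phi(PP')\cong q^d\,\Psi_\xi(PA_e).$$
Both functors are also full. By Lemma 1, the graded multiplicity of each indecomposable summand of $PP'$ equals that of some summand of $PA_e$, up to a power of $q$. Both multiplicities are bar-invariant, so this power is $1$. Theorem A for $\tilde\Gamma$ now gives the claim.

Let $*$ be the anti-automorphism that fixes $E_i$ and $F_i$ and sends $1_\kappa$ to $1_{-\kappa}$. It preserves the canonical bases [Ka, §4.3]. So $b\cdot e^-1_\kappa$ has the same coefficients as $c^-\cdot b^*$, where $c=e^*$.

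Apply the claim to this last product, over $\tilde\Gamma$. Its nonzero coefficients occur in a product $c^-c'^-1_{\kappa'}$ for a quiver with one further vertex. These are the coefficients of $cc'$, which proves the first assertion.

In Lusztig's construction [Lu, Chapters 9 and 13], $cc'$ is the class of the direct image of a simple perverse sheaf of geometric origin under a projective morphism. Let $\sum_rm_rq^r$ be the multiplicity of a simple perverse sheaf in this direct image. The relative hard Lefschetz theorem [BBD, 6.2.10] gives
$$m_r=m_{-r},\qquad m_r\ge m_{r+2}\quad(r\ge0).$$
Hence the multiplicity equals $\sum_{r\ge0}(m_r-m_{r+2})[r+1]$, a sum of quantum integers.

Finally, apply Lemma 1 to the equivariant functor (4). Together with Theorem B and bar-invariance, it shows that every nonzero matrix coefficient of $\dot B$ on $V_{\underline\lambda}$ is a structure constant of $\dot B(\hat\Gamma)$. ∎

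## 8. Proof of Theorem D

Fix an even $n$ with $\tau^n=1$, and a primitive $n$-th root of unity $\omega$. Relabelling diagrams gives an action of $\tau$ on $\mathcal U$. The $\tau$-fixed weights are the weights of $J$.

Consider pairs $(x,\phi)$, where $x$ is a 1-morphism between fixed weights and $\phi:\tau x\to x$ satisfies $\phi\circ\tau\phi\circ\dots\circ\tau^{n-1}\phi=\mathrm{id}$. The twisted Grothendieck ring $K^\tau$ [Lu, 11.1] is spanned over $\mathbb Z[\omega][q^{\pm1}]$ by their classes, subject to:

* additivity;
* $[x,\omega\phi]=\omega[x,\phi]$;
* $[x,\phi]=0$ if $x$ is a direct sum of two or more objects that $\phi$ permutes cyclically.

This ring has a basis with one element $[P,\phi]$ for each $\tau$-stable self-dual indecomposable $P$. Since $\operatorname{End}(P)_0=\mathbb C$, the map $\phi$ is unique up to a power of $\omega$.

Let $\langle(x,\phi),(y,\phi')\rangle$ be the graded trace of $f\mapsto\phi'\circ\tau f\circ\phi^{-1}$ on $\overline{\operatorname{Hom}}(x,y)$. This form is linear in the second variable. It is antilinear in the first, with respect to $q\mapsto q^{-1}$ and $\omega\mapsto\omega^{-1}$. By Theorem A, its Gram matrix in the above basis is the identity modulo $q\mathbb C[[q]]$.

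For an orbit $j\in J$, put $E_j=\prod_{i\in j}E_i$ and $F_j=\prod_{i\in j}F_i$. The crossings that reorder the factors give them equivariant structures.

**Step 1: the two halves.** McNamara [Mc, Theorem 6.1] proves the following for a subring $A\subset\mathbb Z[\omega+\omega^{-1}]$. Over $A[q^{\pm1}]$, the integral form of $\mathbf f(J)$ is isomorphic to the span of the self-dual indecomposable equivariant projective $R$-modules in their twisted Grothendieck ring. The isomorphism sends $\theta_j$ to the product over the orbit $j$. It respects products, bar involutions and forms.

Expand $b\in B(J)$ in this basis, with coefficients $c_P\in A[q^{\pm1}]$. The $c_P$ are bar-invariant, and both bases are almost orthonormal, using (F4). The lowest coefficient of $(b,b)$ is a sum of real squares. It follows that the $c_P$ are constants with $\sum c_P^2=1$.

The $c_P$ are totally real algebraic integers whose conjugates all have absolute value at most $1$. So one of them is $\pm1$ and the rest vanish. Since $n$ is even, the sign can be absorbed in $\phi$. Thus $b$ is the class of an equivariant indecomposable, indexed by some $\tilde b\in B^\tau$.

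The map $b\mapsto\tilde b$ is injective. It is bijective because $B(J)$ and $B^\tau$ have the same size in each weight [Lu, 14.4]. All of this applies to both the $E$-strands and the $F$-strands.

**Step 2: the homomorphism.** Strands with distinct labels in one orbit $j$ pass through each other freely. They give $|j|$ commuting copies of the $\mathfrak{sl}_2$ 2-category, which $\tau$ permutes cyclically.

Take the product over $i\in j$ of the isomorphisms lifting $(E_iF_i-F_iE_i)1_\zeta=[\zeta_i]1_\zeta$. Only the summands that make the same choice in every factor survive in $K^\tau$. Hence
$$(E_jF_j-F_jE_j)1_\zeta=[\zeta_j]_{q^{|j|}}1_\zeta.$$
For $j\ne j'$, the block crossing $E_jF_{j'}\cong F_{j'}E_j$ is equivariant, by the braid relations for three distinct labels. The Serre relations hold by Step 1. We obtain an algebra homomorphism
$$\gamma:\dot U(J)\to K^\tau\otimes\mathbb C(q).$$

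**Step 3: the form.** We claim that $\langle\gamma x,\gamma y\rangle=(\bar x,y)$. The nested cups and caps for $E_j,F_j$ are equivariant, and their degrees are $|j|$ times those for a single label. So both sides satisfy the same adjunction rule. They agree on $U^-1_\zeta$ by Step 1 and (F2), and both vanish between different weights. These properties determine the form [Lu, 26.1.2].

**Step 4: the basis.** By Theorem A, the $\tau$-stable self-dual indecomposables with source $\zeta$ have classes $\tilde b\diamond_\zeta\tilde b'$, for $b,b'\in B(J)$. Let $P$ be one of them. We show that
$$\gamma(b\diamond_\zeta b')=[P,\phi]$$
for some $\phi$, by induction on the total height of $\tilde b$ and $\tilde b'$.

By Step 1, $\gamma(b^+b'^-1_\zeta)$ is the class of an equivariant object whose underlying class is $\tilde b^+\tilde b'^-1_\zeta$. Applying (1) for both $\Gamma$ and $J$ gives
$$\gamma(b\diamond_\zeta b')=[P,\phi]+y,\qquad y=\sum_rc_r\,p_r,\quad c_r\in\mathbb C[q^{\pm1}].$$
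Here the $p_r$ are finitely many basis elements of $K^\tau$ of smaller height. By induction, we may take them in $\gamma(\dot B(J))$.

The basis $\dot B(J)$ is almost orthonormal by (F5), and so is the basis of $K^\tau$. By Step 3, both $\langle p_r,y\rangle$ and $\langle y,p_r\rangle$ therefore lie in $q\mathbb C[[q]]$ for all $r$.

The Gram matrix of the $p_r$ is invertible over $\mathbb C[[q]]$. So the first condition gives $c_r\in q\mathbb C[q]$, and the second gives $c_r\in q^{-1}\mathbb C[q^{-1}]$. Hence $y=0$.

Thus $\gamma$ carries $\dot B(J)$ bijectively onto a basis of $K^\tau$ of the required form. It is therefore an isomorphism over $\mathbb Z[\omega][q^{\pm1}]$. ∎
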